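# Level repulsion and the boundary of the localized phase in the Anderson model with anisotropic hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the anisotropic Anderson model, energy level statistics (ELS) and the decay of the states were found numerically to give the same critical disorder $W_c$ [1]. We prove an exact version of this agreement for weakly coupled planes and chains, at every anisotropy. Let $R$ be the normalized two-level correlation in an energy window of width $\exp(-N_*^{\alpha})$, where $N_*$ is the longest side of the sample and $0<\alpha<1$. At a localized energy, $R$ tends to the Poisson value $1$. At every other energy, including a mobility edge, $R$ tends to $0$ for samples of suitable height, which are cubes in the isotropic case. For cubes at any anisotropy, the size dependence of $R$ separates the two cases by a power of the system size. This gives a converse to Minami's theorem on the absence of level repulsion.

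**Keywords:** metal-insulator transition, level repulsion, anisotropic systems

## 1 Introduction

The metal-insulator transition (MIT) of the anisotropic Anderson model has been located by transfer matrices [2], by multifractal analysis [3] and, by Milde and Römer, through the size dependence of the ELS [1]. The values of $W_c$ agree reasonably well. The critical ELS of cubes drifts towards Poisson statistics as the anisotropy grows [1], and it depends on the sample shape [4,5].

The rigorous basis of the ELS method is one-sided. Minami proved that localization implies Poisson statistics [6]; see [7] for refinements. The localized phase has been characterized by Green's functions [8], and by transport and eigenfunction correlations [9]. For the isotropic model, a recent preprint reports absolutely continuous spectrum at weak disorder [10], and GOE statistics has been proved for disorder that vanishes as a power of the system size [11]. These results leave open whether levels must repel as soon as localization fails, and in particular whether they repel at the MIT.

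Here we show that they do, with no assumption on the nature of the non-localized states. The ELS therefore determines the localized phase exactly.

The picture of repulsion caused by tunneling goes back to Mott; see Sivan and Imry [12]. The analogy between $-\ln|G|$ and first-passage percolation is also known [13]. Our Propositions 4 and 5 are counterparts of L. Chayes' theorem that critical passage times grow more slowly than any power [14], and counting disjoint cutsets is a standard percolation device. The new ingredient is a notion of insulating wall for the Schrödinger equation to which this device applies.

## 2 The anisotropic Anderson model and its level correlations

The Hamiltonian is $H=T+V$. The site energies $V_x$ are independent and uniform in $J=[-W/2,W/2]$, and $T$ is the nearest-neighbor hopping with amplitude $t_j$ along $e_j$. For $0\le\gamma<1$ we consider

- *weakly coupled planes*, with $t_1=t_2=1$ and $t_3=1-\gamma$;
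- *weakly coupled chains*, with $t_1=t_2=1-\gamma$ and $t_3=1$.

We fix $W>0$ and an energy inside the spectrum, $|E|<2(t_1+t_2+t_3)+W/2$.

The sample $\Lambda$ is periodic, with sides $(N_1,N_2,N_3)=(N,N,M)$ and $n=N^2M$ sites. A family $M=M(N)$ is *admissible* if $N^{1/\kappa}\le M\le N^\kappa$ for some fixed $\kappa$. We write $H_S$ for the restriction of $H$ to a set $S$, and put $G_S=(H_S-E)^{-1}$ and $G=G_\Lambda$.

Fix $0<\alpha<1$ and let
$$N_*=\max(N,M),\qquad \omega=\exp(-N_*^\alpha),\qquad I=[E-\omega/2,\,E+\omega/2].$$
If $\mathcal N$ is the number of levels in $I$, we define
$$R=\frac{\langle\mathcal N(\mathcal N-1)\rangle}{\langle\mathcal N\rangle^2}. \tag{1}$$
Independent levels give $R=1$, and complete repulsion means $R=0$. The number variance equals $\langle\mathcal N\rangle-(1-R)\langle\mathcal N\rangle^2$.

For $\Gamma_L=[-L,L]^3\cap\mathbb Z^3$ let
$$g_L=\max_{|y|_\infty=L}\langle|G_{\Gamma_L}(0,y)|^{1/5}\rangle .$$
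We call $E$ *localized* if $g_L$ decays exponentially. This is the finite-volume form [8] of the Aizenman–Molchanov condition [15]. It holds at large $W$, and it implies exponential and dynamical localization near $E$.

We use four known results.

**(F1) Finite-volume criterion** ([8], Theorem 1.2 and Section 3). There is an $L_0$, locally bounded in $W$, such that $E$ is localized if $g_L<L^{-7}$ for one $L\ge L_0$.

**(F2) Wegner estimate** [16]. For an interval $I'$, the average of $1_{I'}(H_S)(x,x)$ over $V_x$ is at most $|I'|/W$. Hence $\mathbb P(\|G_S\|>a)\le 2|S|/(Wa)$.

**(F3) Minami estimate** [6,17]. For $\operatorname{Im}\zeta>0$ and $x\ne y$, the determinant of the $\{x,y\}$ block of $\operatorname{Im}(H-\zeta)^{-1}$, averaged over $V_x,V_y$, is at most $\pi^2/W^2$.

**(F4) Van den Berg–Kesten–Reimer inequality** ([18], and [19] for continuous variables). Borel events $\mathcal A_1,\dots,\mathcal A_k$ *occur disjointly* if there are disjoint sets $S_1,\dots,S_k$, which may depend on $V$, such that the values of $V$ on $S_i$ alone force $\mathcal A_i$. The probability of this is at most $\prod_i\mathbb P(\mathcal A_i)$.

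## 3 Results

Two levels can share a narrow window only if tunneling between their states is very weak. In an insulator this holds for distant states. The main task is to show that such weak tunneling in all directions already forces localization.

**Theorem.** *Let $\gamma,W,E,\alpha$ be as above. The following hold as $N\to\infty$, with constants $c,C>0$ independent of $N$.*

*(a) If $E$ is localized, then $R\to1$ along every admissible family. For cubes, $|1-R|\le CN^{-3(1-\alpha)}$.*

*(b) If $E$ is not localized, then $R\le\exp(-N^c)$ along some admissible family. For $\gamma=0$ this holds for cubes.*

*(c) If $E$ is not localized, then cubes satisfy $1-R\ge N^{-2(1-\alpha)-\varepsilon}$ for every $\varepsilon>0$.*

*(d) In either case, $R\le1+\exp(-N^c)$ along every admissible family.*

Part (a) is a narrow-window version of Minami's theorem. Parts (b) and (c) are the converse.

Throughout the proof,
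$$\lambda=N^\delta,\qquad 0<\delta\le\alpha/10,\qquad \lambda\le M\le N^{1/\delta},$$
and $N$ is large. Thus $\omega\le e^{-\lambda^{10}}$, and $e^{c\lambda}$ exceeds every fixed power of $n$. Constants may depend on $\gamma,W,E,\alpha,\delta$ only.

An event is *typical* if it has probability at least $1-e^{-c\lambda}$. Polynomially many typical events have a typical intersection. By (F2), typically $\|G_S\|\le e^\lambda$ for any polynomial number of prescribed sets $S\subset\Lambda$. We use this without further comment. A function $u$ is a *solution on $S$* if $(H-E)u$ vanishes on $S$.

### The Green's function as a distance

Put $d(x,y)=\lambda-\ln|G(x,y)|$, and let $d(X,Y)$ be its minimum over $X\times Y$.

**Lemma 1.** *Typically, for all $x,y,z$,*
$$d(x,z)\le d(x,y)+d(y,z),\qquad 0\le d(x,y)\le50\lambda\max(1,|x-y|_1). \tag{2}$$

*Proof.* Nonnegativity follows from $\|G\|\le e^\lambda$.

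As a function of $V_y$, the entry $G(x,z)$ is a ratio of affine functions, with derivative $-G(x,y)G(y,z)$. Unless it vanishes identically, its logarithmic derivative is a sum of at most two terms $\pm1/(V_y-v)$. So, outside an event of probability at most $8e^{-\lambda}/W$,
$$|G(x,y)G(y,z)|\le e^\lambda|G(x,z)|.$$
This is the triangle inequality.

Next let $y=x+e_j$, and let $F$ consist of the ten other neighbors of $x$ and $y$. By the Schur complement formula, the block of $G$ on $F\cup\{x,y\}$ is the inverse of a matrix $Z$. This matrix is the diagonal potential plus a matrix independent of these twelve site energies. Typically $\|Z\|\le Ce^\lambda$. Also $Z_{xy}=t_j$, because $x$ and $y$ have no neighbors outside the block.

The cofactor of $Z$ that gives $G(x,y)$ is affine in each $V_z$, $z\in F$, and its coefficient of $\prod_{z\in F}V_z$ is $\pm t_j$. Apply the bound $\mathbb P(|aV_z+b|<e^{-\lambda}|a|)\le2e^{-\lambda}/W$ to one variable after another. It shows that the cofactor typically has modulus at least $t_je^{-10\lambda}$. Since $|\det Z|\le Ce^{12\lambda}$, we get $d(x,y)\le24\lambda$. The triangle inequality gives the rest. ∎

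### Insulating walls

For $U\subset\Lambda$ define the Wronskian $w_U(u,u')=u^{\mathsf T}[T,1_U]u'$. It does not involve $V$. With $f=(H-E)u$ and $f'=(H-E)u'$ we have
$$w_U(u,u')=f^{\mathsf T}(1_UG-G1_U)f'=\sum_{x\in U,\;y\notin U}G(x,y)\,[f(x)f'(y)-f(y)f'(x)].$$
In particular,
$$w_U(G\delta_x,G\delta_y)=G(x,y)\qquad(x\in U,\ y\notin U). \tag{3}$$
If $u,u'$ are solutions on a set $S$ disjoint from $U$, the same formula gives
$$|w_U(u,u')|\le Cn\,\|u\|\|u'\|\max_{x\in U,\;y\notin U\cup S}|G(x,y)|. \tag{4}$$

The next lemma turns an unlikely connection into a typical, slightly weaker one.

**Lemma 2.** *Let $X,Y$ be nonrandom sets, $a\ge\lambda$ and $p\ge\lambda^{-4}$. If $\mathbb P(d(X,Y)\le a)\ge p$, then typically $d(X,Y)\le Ca\lambda/p$.*

*Proof.* Call a pair of disjoint sets $(U,S)$ a *wall* if $X\subset U$, $Y\cap(U\cup S)=\emptyset$, and
$$|w_U(u,u')|\le e^{-a-2\lambda}\|u\|\|u'\|$$
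for all solutions $u,u'$ on $S$. For given $(U,S)$, this condition depends only on the potential in $S$. Let $\mathcal W$ be the event that a wall exists. It is semialgebraic in $V$, hence Borel.

If $\mathcal W$ holds and $\|G\|\le e^\lambda$, then (3) gives $d(X,Y)\ge a+\lambda$. Therefore $\mathbb P(\mathcal W)\le1-p/2$.

Put $b=50a$ and $k=\lceil2\lambda/p\rceil$. Suppose that (2) holds and $d(X,Y)>(k+1)b$. Define
$$U_i=\{z:d(X,z)\le ib\},\qquad S_i=U_{i+1}\setminus U_i .$$
By (2), $X\subset U_1$, and $d(x,y)\ge b$ whenever $x\in U_i$ and $y\notin U_{i+1}$. By (4), each pair $(U_i,S_i)$ with $1\le i\le k$ is a wall. The sets $S_i$ are disjoint, so $\mathcal W$ occurs $k$ times disjointly. By (F4), this has probability at most $(1-p/2)^k\le e^{-\lambda}$. ∎

### Transmission at a non-localized energy

For integers $1\le L_j\le N_j/10$, let
$$Q=\prod_j[0,L_j-1],\qquad Q'=\prod_j[-L_j,2L_j-1].$$
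Let $\partial Q'$ consist of both endpoints of all bonds leaving $Q'$.

**Lemma 3.** *If $E$ is not localized, then for large $N$ and all such $L_j$,*
$$\mathbb P\big(d(Q,\partial Q')\le10\lambda\big)\ge p_0:=(36e)^{-27}.$$

*Proof.* Call $Q$ *good* if every solution $u$ on $Q'$ satisfies
$$\max_Q|u|\le e^{-8\lambda}\max_{\partial Q'}|u|,$$
and *bad* otherwise. This depends only on the potential in $Q'$. Since $u1_{Q'}=G[T,1_{Q'}]u$, the box is good whenever $d(Q,\partial Q')>10\lambda$.

Suppose the claim fails for arbitrarily large $N$, and tile $\mathbb Z^3$ by translates of the offending $Q$. Each tile is bad with probability less than $p_0$. Tiles whose indices agree modulo $3$ are independent.

There are at most $36^r$ face-connected sets of $r$ tiles containing $Q$, and each includes at least $r/27$ independent tiles. So the cluster of bad tiles containing $Q$ has $r$ or more tiles with probability at most $36^rp_0^{r/27}=e^{-r}$.

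Take $r=\lfloor\lambda/8\rfloor$. There are at most $36^r\le e^{\lambda/2}$ possible clusters with fewer than $r$ tiles. By (F2) and a union bound over these, the union $S$ of the cluster typically satisfies $|S|\le rn$ and $\|G_S\|\le e^\lambda$.

Let $L=n^2$, $|y|_\infty=L$ and $u=G_{\Gamma_L}\delta_y$. Then $u$ is a solution on $\Gamma_{L-1}$, and typically $\|u\|\le e^\lambda$. If $Q$ is good, $|u(0)|\le e^{-7\lambda}$. Otherwise every site adjacent to $S$ lies in a good tile, where $|u|\le e^{-7\lambda}$. Solving the equation in $S$ then gives
$$|u(0)|\le6\sqrt{|S|}\,\|G_S\|\,e^{-7\lambda}\le e^{-5\lambda}.$$

On the exceptional event we use the Cauchy–Schwarz inequality and $\langle\|G_{\Gamma_L}\|^{2/5}\rangle\le CL^{6/5}$, which follows from (F2). Altogether $g_L\le e^{-c\lambda}<L^{-7}$. By (F1), $E$ is localized, a contradiction. ∎

Let $\Omega$ be the event on which (2) holds and
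$$d(X,Y)\le a_0:=C_1\lambda^6$$
for every pair of rectangular boxes with $\mathbb P(d(X,Y)\le10\lambda)\ge\lambda^{-4}$. By Lemmas 1 and 2, $\Omega$ is typical for a suitable $C_1$. It is invariant under all lattice symmetries of the sample that preserve $T$. Define the nonrandom function
$$m(\xi)=\sup_\Omega\,\max_x\,d(x,x+\xi),\qquad \xi\in\mathbb Z^3 .$$
It is subadditive and invariant under these symmetries, which include the coordinate reflections. Call direction $j$ *open* if $m(ke_j)\le\lambda^7$ for all integers $k$.

**Proposition 4.** *If $E$ is not localized and $N$ is large, at least one direction is open.*

*Proof.* Put $K=\sqrt\lambda$. For $a\ge a_0$, let $\ell_j=\ell_j(a)$ be the largest integer $\ell\le N_j$ such that $m(ke_j)\le a$ for all $|k|\le\ell$. By (2), $\ell_j\ge1$. Assume that
$$K\ell_j(a)\le N_j/10\qquad(j=1,2,3). \tag{5}$$
We show that then
$$\ell_j(Ca\ln\lambda)\ge K\ell_j(a)\quad\text{for some }j. \tag{6}$$

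Take $L_j=k_j\ell_j$ with integers $1\le k_j\le K$. Cover $Q'\cup\partial Q'$ by at most $CK^3$ cells of size $\ell_1\times\ell_2\times\ell_3$. By Lemma 3, there are a cell $X$ meeting $Q$ and a cell $Y$ meeting $\partial Q'$ with
$$\mathbb P(d(X,Y)\le10\lambda)\ge cK^{-6}\ge\lambda^{-4}.$$
On $\Omega$, these cells are within distance $a$, and each has diameter at most $3a$. The same holds for all translates of the pair.

Hence $m(\xi)\le7a$ for a vector $\xi$ from $Q$ to $\partial Q'$. For some $j$ we have $L_j\le|\xi_j|\le2L_j$. Adding to $\xi$ its reflection in the other two coordinates gives
$$m(se_j)\le14a\quad\text{for an integer }s\in[2L_j,4L_j]. \tag{7}$$

Start with $k_1=k_2=k_3=1$. Apply (7), double $k_j$ for the direction obtained, and repeat until some $k_j$ exceeds $K$. For that direction, and every $i\ge0$ with $2^i\le K$, we have then found a step
$$s_i\in[2^{i+1}\ell_j,\,2^{i+2}\ell_j]\quad\text{with}\quad m(s_ie_j)\le14a .$$
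Subtracting each $s_i$ at most twice, in decreasing order of $i$, reduces any integer $k\in[0,2K\ell_j]$ to an integer in $[0,4\ell_j)$. Thus
$$m(ke_j)\le28a(1+\log_2K)+4a,$$
which proves (6).

The $\ell_j(a)$ are nondecreasing in $a$, and their product is at most $n$, which is bounded by a fixed power of $K$. Starting from $a_0$, we can therefore apply (6) only a bounded number of times. So (5) fails, for some $j$, at some $a\le\lambda^6(\ln\lambda)^C$. Subadditivity then gives $m(ke_j)\le(10K+1)a\le\lambda^7$ for all $k$. ∎

We now compensate for the anisotropy by choosing the height of the sample.

**Proposition 5.** *Let $E$ be non-localized and $\delta=\alpha/10$. For every large $N$ there is an $M\in[\lambda,N^{1/\delta}]$ such that typically*
$$|G(x,y)|\ge\omega^{1/2}\quad\text{for all }x,y\in\Lambda .$$
*For $\gamma=0$ one can take $M=N$.*

*Proof.* It suffices to show that typically $d\le N_*^\alpha/2$ everywhere. In an isotropic cube all directions are open, by Proposition 4 and symmetry, so $d\le3\lambda^7$ on $\Omega$.

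In general, consider the layers $0,\dots,h$ of a bar with periodic $N\times N$ cross section, where $h\ge2$. Define
$$\theta_h=\max\Big|t_3\sum_r\big[u(r,1)u'(r,0)-u(r,0)u'(r,1)\big]\Big| .$$
Here $r$ runs over the cross section, and the maximum is over unit vectors $u,u'$ on these layers that are solutions on the layers $1,\dots,h-1$. The variable $\theta_h$ is nonincreasing in $h$, and its law does not depend on $M$. Call $h$ *transparent* if
$$\mathbb P(\theta_h\ge e^{-\lambda^8})\ge1/3 .$$
We need two observations.

(A) *If direction 3 is open in the sample of height $2h$, then $h$ is transparent.* Apply (3) with $U$ the layer $0$. This gives
$$|G(0,he_3)|\le(\theta_h+\theta_h')\|G\|^2,$$
where $\theta'_h$ belongs to the mirror slab and has the same law as $\theta_h$. Typically, therefore, one of the two is at least $e^{-\lambda^8}$.

(B) *Let $k$ be transparent and $M\ge k+3$. Let $X$ be the union of the layers $-1,0$, and $Y$ the union of the layers $k,k+1$. Then typically $d(X,Y)\le C\lambda^9$.* Extended by zero, the functions in the definition of $\theta_k$ are solutions outside $X\cup Y$. So (4) with $U=X$ gives $\theta_k\le Cn\max_{X\times Y}|G|$. Hence $\mathbb P(d(X,Y)\le2\lambda^8)\ge1/3$, and Lemma 2 applies.

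By (2) and (A), $\lceil\lambda\rceil$ is transparent. Let $h$ be the largest transparent integer not exceeding $h_1=\lceil N^{2/\alpha}\rceil$, and set $M=2h+2$. Apply (B) to all $2\le k\le h$ and all vertical translates. Together with (2), this shows that typically
$$\max_{x,y}d(x,y)\le C\lambda^9+2\max_{x_3=y_3}d(x,y).$$

If $h<h_1$, then $h+1$ is not transparent, so by (A) direction 3 is not open. By Proposition 4 and $t_1=t_2$, directions 1 and 2 are both open. The right side is then at most $C\lambda^9$, while $N_*^\alpha\ge\lambda^{10}$.

If $h=h_1$, the right side is at most $C\lambda^9+C\lambda N$ by (2), while $N_*^\alpha\ge N^2$. ∎

### From the Green's function to the levels

Let $\Pi=1_I(H)$. The self-energy $\Sigma_x=V_x-1/G(x,x)$ does not depend on $V_x$. Neither does the function $\chi_x=G\delta_x/G(x,x)$. Typically $|\Sigma_x|$ and $\|\chi_x\|$ are at most $Ce^\lambda$. If $H^{x,v}$ denotes $H$ with $V_x$ replaced by $v$, then
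$$(H^{x,v}-E)\chi_x=(v-\Sigma_x)\delta_x . \tag{8}$$
Put $\rho=\mathbb P(\Sigma_x\in J)$. Part (i) below is a finite-volume form of Wegner's lower bound on the density of states [16].

**Lemma 6.**

*(i) $\rho\ge c$.*

*(ii) Typically $\Sigma_x$ has distance at least $e^{-\lambda}$ from $\pm W/2$.*

*(iii) $\langle\Pi(x,x)\rangle=(\omega/W)\,(\rho+O(e^{-c\lambda}))$.*

*Proof.* (i) Choose $0<w<W/2$ with $|E|<2(t_1+t_2+t_3)+w$. On a cube of side $\ell$, the eigenvalues of $T$ are $\sum_j2t_j\cos(\pi k_j/(\ell+1))$. For large $\ell$, at least $c\ell^3$ of them lie in $(E-w,E+w)$. Detaching the cube from $\Lambda$ is a perturbation of rank at most $12\ell^2$. Fix $\ell$ with $c\ell^3>24\ell^2$.

Resample the potential in this cube. With probability at least some $c'>0$, all old values are below $-w$ and all new values are above $w$. The number of levels below $E$ then changes. If we resample one site at a time, it can change at site $x$ only if the current $\Sigma_x$ lies in $J$. Every intermediate configuration has the original law, so $\ell^3\rho\ge c'$.

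(ii) Let $v=\pm W/2$. By (8), $|\Sigma_x-v|\le e^{-\lambda}$ implies that $H^{x,v}$ has a level within $e^{-\lambda}$ of $E$. The eigenvalue equation at a neighbor of $x$ shows that every normalized eigenfunction has weight at least $c$ off $x$. Applying (F2) at the other sites bounds the probability by $Cne^{-\lambda}$.

(iii) Let $\Sigma_x(\zeta)$ be the self-energy at energy $\zeta$. The spectral measure of $\delta_x$ has mass $1/\Sigma_x'(\zeta)$ at each root of $\Sigma_x(\zeta)=V_x$. A change of variables gives
$$\langle\Pi(x,x)\rangle=\frac1W\int_I\mathbb P(\Sigma_x(\zeta)\in J)\,d\zeta .$$
Typically $|\Sigma_x(\zeta)-\Sigma_x|\le C\omega e^{2\lambda}$ on $I$. Now use (ii). ∎

Define
$$\mathcal D=\Pi(x,x)\Pi(y,y)-\Pi(x,y)^2,\qquad q(x,y)=\frac{\langle\mathcal D\rangle}{\langle\Pi(0,0)\rangle^2}\ge0 .$$
Since $\mathcal N(\mathcal N-1)=(\operatorname{Tr}\Pi)^2-\operatorname{Tr}\Pi^2$, translation invariance gives
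$$R=\frac1n\sum_{y\ne0}q(0,y). \tag{9}$$

**Lemma 7.** *Let $x\ne y$, and let $\mathcal E$ be the event $\{\Sigma_x\in J,\ \Sigma_y\in J\}$.*

*(i) If typically $|G(x,y)|\ge\omega^{1/2}$, then $q(x,y)=O(e^{-c\lambda})$.*

*(ii) If typically $|G(x,y)|\le\omega^3$, then $q(x,y)=\mathbb P(\mathcal E)/\rho^2+O(e^{-c\lambda})$.*

*(iii) Always, $q(x,y)\le1+O(e^{-c\lambda})$.*

*Proof.* Let $\bar{\mathcal D}$ be the average of $\mathcal D$ over new values $v=(v_x,v_y)$ of the two site energies, so that $\langle\mathcal D\rangle=\langle\bar{\mathcal D}\rangle$. We have $\Pi\le\omega\operatorname{Im}(H-E-i\omega/2)^{-1}$, so (F3) gives $\bar{\mathcal D}\le C\omega^2$ in every configuration. By Lemma 6, atypical configurations contribute $O(e^{-c\lambda})$ to $q$. We may therefore assume (2), Lemma 6(ii) and the usual resolvent bounds. Put $\sigma=e^{-10\lambda}$.

*Reduction to two sites.* Write the Schur complement of $H-\zeta$ on $\{x,y\}$ as $\operatorname{diag}(V_x,V_y)-A(\zeta)$. Put
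$$A=A(E),\qquad Z=\operatorname{diag}(V_x,V_y)-A .$$
Then $Z^{-1}$ is the $\{x,y\}$ block of $G$, and $\|Z^{\pm1}\|\le Ce^\lambda$. Hence $|A_{xy}|$ and $|G(x,y)|$ agree within a factor $e^{3\lambda}$.

Let
$$\Phi=(\phi_x,\phi_y)=(G\delta_x,G\delta_y)\,Z,\qquad B=\Phi^{\mathsf T}\Phi .$$
The columns of $\Phi$ are the solutions off $\{x,y\}$ with values $(1,0)$ and $(0,1)$ on $\{x,y\}$. They do not depend on $V_x,V_y$. Differentiating the Schur complement gives
$$1\le B\le Ce^{2\lambda},\qquad A(\zeta)=A+(\zeta-E)B+O(\omega^2e^{3\lambda})\quad(\zeta\in I).$$

Now insert the new values $v$. The operator $H_{\Lambda\setminus\{x,y\}}$ has no level in $I$. By the inertia formula for Schur complements, $I$ contains at most two levels of $H$, and it contains two exactly when
$$A(E-\omega/2)\le\operatorname{diag}(v)\le A(E+\omega/2).$$
Consequently the matrix inequality
$$-\tfrac{s\omega}{2}B\le\operatorname{diag}(v)-A\le\tfrac{s\omega}{2}B \tag{10}$$
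is necessary for two levels when $s=1+\sigma$, and sufficient when $s=1-\sigma$.

With fewer than two levels, $\mathcal D=0$. With two, let $\Psi$ be the matrix of their orthonormal eigenvectors, and let $\Psi_0$ consist of its rows $x,y$. The eigenvalue equation gives $\Psi=\Phi\Psi_0+O(\omega e^{2\lambda})$. Thus $\Psi_0^{\mathsf T}B\Psi_0=1+O(\sigma)$, and
$$\mathcal D=(\det\Psi_0)^2=\frac{1+O(\sigma)}{\det B}. \tag{11}$$

*Strong tunneling.* If $|G(x,y)|\ge\omega^{1/2}$, then $|A_{xy}|>\omega\|B\|$. So (10) fails for every $v$, and $\bar{\mathcal D}=0$. This proves (i).

*Weak tunneling.* If $|G(x,y)|<\omega^{1/2}$, the triangle inequality gives $|G(x,z)G(z,y)|\le e^\lambda\omega^{1/2}$. From the definition of $\Phi$ we obtain
$$|A_{xy}|\le\omega^{1/3},\qquad |\phi_x(z)\phi_y(z)|\le\omega^{1/3}\quad\text{for all }z. \tag{12}$$
Hence $|B_{xy}|\le n\omega^{1/3}$ and $\det B=(1+O(\sigma))B_{xx}B_{yy}$. Moreover,
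$$|A_{xx}-\Sigma_x|=|A_{xy}G(x,y)/G(x,x)|\le\sigma, \tag{13}$$
and likewise for $y$.

Condition (10) confines $v_x$ to an interval of length $s\omega B_{xx}$ centered at $A_{xx}$. By (13) and Lemma 6(ii), this interval lies in $J$ if $\Sigma_x\in J$, and misses $J$ otherwise. The same holds for $v_y$. With (11), this gives
$$\bar{\mathcal D}\le(1+C\sigma)(\omega/W)^2\,1_{\mathcal E}. \tag{14}$$

If $|G(x,y)|\le\omega^3$, then $|A_{xy}|\le\omega^2$. By diagonal dominance, (10) holds with $s=1-\sigma$ whenever
$$|v_z-A_{zz}|\le(1-2\sigma)\,\omega B_{zz}/2\qquad(z=x,y).$$
So the reverse of (14) holds with the factor $1-C\sigma$. This proves (ii).

*Absence of attraction.* Let $\mathcal F_x$ be the event that there are $v\in J$ and a function $\varphi$ with
$$\varphi(x)=1,\qquad \|(H^{x,v}-E)\varphi\|\le e^{-5\lambda}.$$
This event is semialgebraic, and it is forced by the potential on the support of $\varphi$. Pairing (8) with $\varphi$ typically gives $|v-\Sigma_x|\le Ce^{-4\lambda}$. By Lemma 6(ii),
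$$\mathbb P(\mathcal F_x)\le\rho+O(e^{-c\lambda}).$$

Suppose that tunneling is weak and $\mathcal E$ holds. In $\phi_x$ and $\phi_y$, replace all entries of modulus at most $\sigma$ by zero. By (12), the resulting functions have disjoint supports. We have
$$(H^{x,\Sigma_x}-E)\phi_x=(\Sigma_x-A_{xx})\delta_x-A_{xy}\delta_y,$$
and the truncation adds an error of norm at most $C\sqrt n\,\sigma$. The same holds for $y$. So $\mathcal F_x$ and $\mathcal F_y$ occur disjointly. By (F4), this has probability at most $\rho^2+O(e^{-c\lambda})$. Strong tunneling contributes nothing, so (14) gives (iii). ∎

### Proof of the Theorem

Part (d) follows from (9) and Lemma 7(iii), with $\delta<1/\kappa$. Part (b) follows from (9), Proposition 5 and Lemma 7(i).

For (c), take an open direction of the cube, which exists by Proposition 4. Consider the sites $y$ within lattice distance $N^\alpha/(200\lambda)$ of the axis through $0$ in that direction. On $\Omega$ they satisfy
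$$d(0,y)\le\lambda^7+N^\alpha/4\le N^\alpha/2 .$$
There are at least $cN^{1+2\alpha-2\delta}$ such sites. Apply Lemma 7(i) to them and Lemma 7(iii) to all others. Then (9) gives
$$1-R\ge cN^{-2(1-\alpha)-2\delta}-O(e^{-c\lambda}).$$
Choosing $\delta<\varepsilon/2$ proves (c).

For (a), take $\delta<1/\kappa$. Choose $\ell=\lceil C_2\lambda\rceil$ with $g_\ell\le e^{-3\lambda}$. The boxes $\Gamma=x+\Gamma_\ell$ fit into the sample. By Markov's inequality, typically $|G_\Gamma(x,z)|\le e^{-10\lambda}$ for all $x$ and all boundary sites $z$ of $\Gamma$. The resolvent identity then gives
$$|G(x,y)-G_\Gamma(x,y)|\le e^{-9\lambda}\max_{|z-x|_\infty=\ell+1}|G(z,y)|, \tag{15}$$
where $G_\Gamma(x,y)=0$ for $y\notin\Gamma$. Iterating (15) yields $|G(x,y)|\le\omega^3$ whenever $|x-y|_\infty\ge C_3N_*^\alpha$.

For $y=x$, (15) shows that $\Sigma_x$ typically differs by at most $Ce^{-6\lambda}$ from the self-energy computed in $\Gamma$. Self-energies in disjoint boxes are independent. With Lemma 6(ii), we get $\mathbb P(\mathcal E)=\rho^2+O(e^{-c\lambda})$ for the distant pairs above. By Lemma 7(ii), these pairs have $q=1+O(e^{-c\lambda})$.

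The remaining terms in (9) are bounded, by Lemma 7(iii). They form a fraction at most $CN_*^{\alpha-1}$ of all terms, and at most $CN^{3(\alpha-1)}$ in a cube. This proves (a). ∎

### The critical disorder

Taking $\alpha=1/4$ in (a) and (c) gives a test that uses only the eigenvalues of periodic cubes.

**Corollary.** *For planes and chains, every $0\le\gamma<1$ and every $W>0$, cubes with $\omega=\exp(-N^{1/4})$ satisfy*
$$\lim_{N\to\infty}N^2(1-R)=\begin{cases}0&\text{if $E$ is localized},\\ \infty&\text{otherwise.}\end{cases}$$

Let $W_c(\gamma)$ be the supremum of the disorders at which $E=0$ is not localized, with $W_c=0$ if there are none. By the Corollary, it equals the supremum of the disorders at which $N^2(1-R)$ diverges. So the critical disorders defined by localization and by this level statistic are identical.

By (F2) and uniform integrability, $g_L$ is continuous in $(E,W)$. By (F1), the localized set is therefore open. Hence parts (b) and (c) apply at every mobility edge, and at $W=W_c$ itself whenever $W_c>0$.

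## 4 Conclusions

The agreement between ELS and localization found numerically in [1] is exact when the ELS is measured by (1). For every anisotropy, the size dependence of $R$ in cubes determines the localized phase. If the sample height may also be adjusted, the smallest limiting value of $R$ is $1$ in the localized phase and $0$ everywhere else, including the MIT. Thus no anisotropy $\gamma<1$ removes level repulsion at the transition. This fits the observation that reshaping the sample reverses the drift towards Poisson statistics [4].

Our windows are much narrower than the mean level spacing, so the theorem does not determine the critical $P(s)$ at $s$ of order one. It also gives no value or lower bound for $W_c(\gamma)$. For $\gamma>0$, the height in (b) depends on the parameters, and we have not shown that it can be taken proportional to $N$.

## References

[1] F. Milde and R. A. Römer, Ann. Phys. (Leipzig) **7**, 452 (1998), arXiv:cond-mat/9811186.

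[2] I. Zambetaki, Q. Li, E. N. Economou and C. M. Soukoulis, Phys. Rev. Lett. **76**, 3614 (1996).

[3] F. Milde, R. A. Römer and M. Schreiber, Phys. Rev. B **55**, 9463 (1997).

[4] F. Milde, R. A. Römer and M. Schreiber, Phys. Rev. B **61**, 6028 (2000), arXiv:cond-mat/9909210.

[5] H. Potempa and L. Schweitzer, J. Phys.: Condens. Matter **10**, L431 (1998).

[6] N. Minami, Commun. Math. Phys. **177**, 709 (1996).

[7] F. Germinet and F. Klopp, J. Eur. Math. Soc. **16**, 1967 (2014).

[8] M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001), arXiv:math-ph/9910022.

[9] F. Germinet and A. Klein, Duke Math. J. **124**, 309 (2004); J. Stat. Phys. **122**, 73 (2006).

[10] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026), github.com/openai/math.

[11] F. Yang and J. Yin, *Delocalization and bulk universality for finite-volume Anderson models at weak disorder*, arXiv:2612.36895.

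[12] U. Sivan and Y. Imry, Phys. Rev. B **35**, 6074 (1987).

[13] S. Sodin, *Positive temperature versions of two theorems on first-passage percolation*, arXiv:1301.7040.

[14] L. Chayes, Helv. Phys. Acta **64**, 1055 (1991).

[15] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[16] F. Wegner, Z. Phys. B **44**, 9 (1981).

[17] G. M. Graf and A. Vaghi, Lett. Math. Phys. **79**, 17 (2007).

[18] D. Reimer, Combin. Probab. Comput. **9**, 27 (2000).

[19] R. Arratia, S. Garibaldi and A. W. Hales, Bernoulli **24**, 433 (2018), arXiv:1508.05337.
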